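\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Frac}{\operatorname{Frac}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}

\title[The Noether inequality for fourfolds]{The Noether inequality for fourfolds and the moduli spaces on the Noether line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the optimal Noether inequality
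\[\Vol(X)\ge \frac{3113\,p_g(X)-7207}{38700}\]
for all smooth projective $4$-folds $X$ of general type with $p_g(X)\ge 85$. With a weaker constant term, the same slope is valid for every $p_g(X)$.

We also classify the equality case. It occurs exactly when $p_g=43n-1$, and the corresponding moduli space is irreducible, unirational and of dimension $19522n+93$. The main work concerns $3$-folds with $p_g=1$ and volume less than $\frac1{12}$, especially those carrying a holomorphic $2$-form.
\end{abstract}
\maketitle

\section{Introduction}

The explicit study of varieties of general type begins with two questions. How small can the canonical volume $\Vol$ be for a given geometric genus $p_g$? Which varieties attain the minimum? We address both questions in dimension four.

\subsection{The Noether inequality for $4$-folds}\

Surfaces of general type satisfy $\Vol\ge 2p_g-4$. For $3$-folds the optimal inequality is $\Vol\ge\frac43p_g-\frac{10}3$. It was suggested by Kobayashi's examples \cite{Kob}, proved for large $p_g$ by Chen--Chen--Jiang \cite{CCJ}, and completed by Chen--Hu--Jiang \cite{CHJ}.

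The problem in higher dimensions is \cite[Question~1.7]{CCJ}. Some linear inequality holds in each dimension \cite{CJ}, and its slope must decay doubly exponentially with the dimension \cite{ETW}. Bie--Du--Yu \cite{BDY1} recently proved that a $3$-fold with $p_g>0$ has volume at least $\frac1{30}$. By the usual restriction argument this gives the slope $\frac1{30}$ for $4$-folds. We find that the optimal slope is $\frac{3113}{38700}=0.0804\ldots$.

\begin{thm}\label{main}
Let $X$ be a smooth projective $4$-fold of general type. Then $\Vol(X)>\frac{3113}{38700}p_g(X)-\frac12$. If $p_g(X)\ge85$, then
\begin{equation}\label{noether}
\Vol(X)\ge\frac{3113\,p_g(X)-7207}{38700}.
\end{equation}
\end{thm}

We do not know whether \eqref{noether} also holds for all $p_g(X)\le84$.

\subsection{Moduli spaces of canonical $4$-folds on the Noether line}\

For $n\ge1$, consider the graded $\OO_{\bP^1}$-algebra freely generated by
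\[\OO(43n)\,s,\quad \OO(59n)\,x,\quad \OO(82n)\,y,\quad \OO(103n)\,z,\quad \OO(287n)\,w\]
in degrees $1,3,4,5,14$. In its relative Proj, consider the hypersurfaces
\begin{equation}\label{model}
w^2=x^9s+y^7+xz^5+\sum c_{ijk}\,x^iy^jz^ks^{28-3i-4j-5k}.
\end{equation}
Here $c_{ijk}$ is a binary form of degree $n(630-70i-90j-112k)$, and the sum runs over the monomials for which this number is positive.

\begin{thm}\label{moduli}
Let $X$ be a smooth projective $4$-fold of general type with $p_g(X)\ge85$.
\begin{enumerate}
\item Equality holds in \eqref{noether} if and only if $p_g(X)=43n-1$ and the canonical model of $X$ is a hypersurface \eqref{model}.
\item For each $n\ge2$, the coarse moduli space of these canonical models is nonempty, irreducible, unirational and of dimension $19522n+93$.
\end{enumerate}
\end{thm}

For $3$-folds the corresponding results are due to Hu--Zhang \cite{HZ} and Coughlan--Hu--Pignatelli--Zhang \cite{CHPZ}. The hypersurfaces \eqref{model} are analogues of the simple fibrations of Coughlan--Pignatelli \cite{CP}.

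\subsection{Key ideas, methods and the outline}\

Standard estimates leave only the case where $|K_X|$ is composed with a pencil of $3$-folds $Y$ with $p_g(Y)=1$ and $\Vol(Y)<\frac1{12}$. Let $s$ be the canonical form of $Y$. To a function $g$ we attach two numbers: the least $k$ for which $gs^k$ is holomorphic, and the least $m$ for which $gs^m$ has logarithmic poles. Weak positivity turns the difference $k-m$ into a Harder--Narasimhan slope. This is a form of Xiao's method \cite{Xiao}. Weak positivity and log canonical thresholds were brought to the Noether problem in \cite{CCJ}.

If $h^{2,0}(Y)=0$, we refine the basket analysis of Chen--Chen \cite{CC} and show that $\Vol(Y)$ is $\frac1{30}$, $\frac1{20}$ or $\frac1{14}$. We then bound the singularities of the canonical divisor. The constant $\frac{3113}{38700}$ comes from the singularity $w^2=y^7+z^5$.

The hardest case is $h^{2,0}(Y)>0$, where no classification is available. Yu \cite{Yu} and Bie--Du--Yu \cite{BDY1,BDY2} studied the derivation defined by a $2$-form. Transverse components, the time coordinate, a distinguished $4$-canonical section and Painlev\'e-type tests all occur in their work. We regard that section as a projective structure on the leaves (cf.\ \cite{DG}). As for modular forms \cite{Zag}, every semi-invariant of binary forms then gives a pluricanonical section, and we control both of its degrees. Either these sections are numerous enough, or they satisfy a differential equation of small weight that can be analysed directly. No baskets are used in this case.

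After the preliminaries in \S\ref{s2}, we prove the slope inequality in \S\ref{s3}. The two classes of $3$-folds are treated in \S\ref{s4} and \S\ref{s5}, and the main theorems are proved in \S\ref{s6}.

\section{Preliminaries}\label{s2}

We work over $\bC$ and use the terminology of \cite{KM}.

\subsection{Known volume estimates}

\begin{thm}\label{known}
Let $Y$ be a smooth projective $3$-fold of general type.
\begin{enumerate}
\item $\Vol(Y)\ge\frac43p_g(Y)-\frac{10}3$ \cite[Theorem~1.1]{CHJ}.
\item $\Vol(Y)\ge\frac13$ if $p_g(Y)\ge2$ \cite[Theorem~1.4]{Chen}, and $\Vol(Y)\ge\frac38$ if $q(Y)>0$ \cite[Theorem~1.5]{Jiang}.
\item If $p_g(Y)>0$ and $\Vol(Y)=\frac1{30}$, then the canonical ring of $Y$ is $\bC[s,x,y,z,w]/(w^2-G_{28}(s,x,y,z))$, with weights $1,3,4,5,14$ \cite[Theorem~1.2]{BDY1}.
\end{enumerate}
\end{thm}

\begin{lem}\label{res}
Let $X$ be a smooth projective $n$-fold of general type, $n\ge2$, which dominates its canonical model. Let $L$ be the pullback of $K_{X_{\rm can}}$.
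\begin{enumerate}
\item Let $S$ be a general irreducible element of a free linear system, with $L-aS$ pseudoeffective and $a>0$. Then $L|_S-\frac a{a+1}K_{S_{\rm can}}$ is pseudoeffective on a common model, and $\Vol(X)\ge a(\frac a{a+1})^{n-1}\Vol(S)$.
\item If $|M|$ is free and big, then $M^n\ge2(h^0(M)-n)$.
\end{enumerate}
\end{lem}

Part (1) follows from Kawamata's extension theorem as in \cite[Corollary~2.3]{CCJ}. Part (2) is Clifford's theorem on a curve section.

\subsection{Weak positivity}

\begin{thm}[{\cite[Theorem~4.13]{Cam}, \cite[Theorem~1.1]{Fuj}}]\label{wp}
Let $(X,\Delta)$ be a projective lc pair and $f:X\to\Gamma$ a surjection onto a smooth curve. If $m(K_X+\Delta)$ is Cartier, then $f_*\OO_X(m(K_{X/\Gamma}+\Delta))$ is nef.
\end{thm}

\subsection{Terminal $3$-folds and Reid's formula}\

On a $\bQ$-factorial terminal $3$-fold, every Weil divisor is locally equivalent to a multiple of $K$. The product of a Cartier divisor with two Weil divisors is an integer. A point contributing just one element to the basket is a cyclic quotient singularity. The index of a point of the canonical model is the least common multiple of the indices of the points above it on a minimal model.

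Suppose that a minimal $3$-fold of general type has $\chi(\OO)=0$, volume $v$ and basket $\{(b,r)\}$. Put $d_1=P_2$ and $d_m=P_{m+1}-P_m$ for $m\ge2$. By \cite[(10.3)]{Reid},
\begin{equation}\label{RR}
d_m=\frac{m^2v}2+\sum\frac r2\,\psi\Big(\frac{mb}r\Big),\qquad \psi(t)=\{t\}(1-\{t\}).
\end{equation}
As $\psi$ is even and subadditive, $\psi(t)\le\psi(2t)+\psi(3t)$. Hence
\begin{equation}\label{RR2}
\sum b=5P_2-P_3,\quad v=2P_2-\sum b+\sum\frac{b^2}r,\quad P_3>P_2,\quad P_4>2P_2.
\end{equation}

\section{The logarithmic degree and a slope inequality}\label{s3}

\begin{setting}\label{set}
Let $Y$ be the canonical model of a $3$-fold of general type with $p_g=1$, and $R=\bigoplus R_m$ its canonical ring. Let $s$ span $R_1$, and put $D=\operatorname{div}(s)$ and $A=\OO(Y\setminus D)$.

For a prime divisor $E$ over $Y$, let $a(E)-1$ be the vanishing order of the form $s$ along $E$. Thus $a(E)=\ell(E)+\ord_ED$, where $\ell(E)$ is the log discrepancy. For $g\in A$ define
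\begin{align*}
\deg g&=\inf\{k\ge0\mid \operatorname{div}(g)+kD\ge0\},\\
\rho(g)&=\inf\{m\ge0\mid \ord_Eg+m\,a(E)\ge0\text{ for all }E\}.
\end{align*}
\end{setting}

Let $B\subseteq A$ be an algebra of dimension $j$ generated by elements $g_i$ with assigned weights $k_i>0$. The polynomials of weight at most $k$ span a space of dimension $(\mu(B)+o(1))k^j/j!$. We have $\mu(B)=1/\prod k_i$ if the $g_i$ are algebraically independent, and $\mu(B)=W/\prod k_i$ if their relations are generated by one polynomial of weight $W$. If $j=3$ and $k_i\ge\deg g_i$, then multiplying $B$ by a basis of $\bC(Y)$ over $\Frac B$ gives
\begin{equation}\label{bez}
K_Y^3\ge[\bC(Y):\Frac B]\,\mu(B).
\end{equation}

\begin{defn}
Take algebraically independent $g_1,g_2,g_3\in A$ and numbers $k_i\ge\deg g_i$ and $k_i\ge m_i\ge\rho(g_i)$. These determine the pair
\[\left(\frac{[\bC(Y):\bC(g_1,g_2,g_3)]}{k_1k_2k_3},\ 4-\sum_{i=1}^3\frac{m_i}{k_i}\right).\]
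We say that $Y$ \emph{has type} $(\epsilon,\lambda)$ if, for all $\epsilon'<\epsilon$ and $\lambda'<\lambda$, some such pair exceeds $(\epsilon',\lambda')$ in both entries.
\end{defn}

\begin{lem}\label{lct}
If $(Y,cD)$ is lc, then $Y$ has type $(K_Y^3,1+\frac{3c}{1+c})$.
\end{lem}
\begin{proof}
We have $a(E)\ge(1+c)\ord_ED$, so $\rho\le\deg/(1+c)$. Take three general sections of a very ample $kK_Y$ and divide them by $s^k$.
\end{proof}

\begin{prop}\label{slope}
Let $f:X\to\Gamma$ be a fibration of a smooth projective $4$-fold of general type over a curve, with $p_g(X)\ge2$. Suppose that the canonical model of a very general fibre $F$ has $p_g=1$ and type $(\epsilon,\lambda)$. Then
\[\Vol(X)\ge\epsilon\big(\lambda(p_g(X)+1)-8\big),\]
and the inequality is strict unless $\Gamma\simeq\bP^1$.
\end{prop}
\begin{proof}
Put $\cE_k=f_*\omega_{X/\Gamma}^{\otimes k}$ and $u=\deg\cE_1$. Write $K_{X/\Gamma}\sim f^*\cE_1+\cD$ with $\cD\ge0$. We may assume that $\cD$ has simple normal crossing support.

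For integers $1\le m\le k$ put $\Delta=\min\{\frac{k-m}m\cD,\cD_{\rm red}\}$. There is an inclusion
\[f_*\OO_X(m(K_{X/\Gamma}+\Delta))\otimes\cE_1^{\otimes(k-m)}\hookrightarrow\cE_k.\]
On $F$ its image contains every $gs^k$ with $\deg g\le k$ and $\rho(g)\le m$. So Theorem~\ref{wp} gives:
\begin{equation}\label{HN}
\begin{gathered}
\text{such a section $gs^k$ lies in the Harder--Narasimhan piece}\\
\text{of $\cE_k$ with slopes at least $(k-m)u$.}
\end{gathered}
\end{equation}

We may assume that $(\epsilon,\lambda)$ is the pair of a triple $g_1,g_2,g_3$. Multiply a basis of $\bC(Y)$ over $\bC(g_1,g_2,g_3)$, chosen in $A$, by the monomials $s^k\prod g_i^{n_i}$ with $\sum n_ik_i\le k-O(1)$. This gives $(\epsilon+o(1))k^3/6$ independent elements of $R_k$. The mean value of $k-\sum n_im_i$ on them is $(\lambda+o(1))k/4$. By \eqref{HN} and Riemann--Roch on $\Gamma$,
\[\Vol(X)\ge\epsilon\big(\lambda u+8(g(\Gamma)-1)\big).\]
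If $\Gamma\simeq\bP^1$, then $u=p_g(X)+1$. Otherwise $u+2g(\Gamma)-2\ge p_g(X)$, and $\lambda\le4$ gives $\Vol(X)\ge\epsilon\lambda p_g(X)$.
\end{proof}

The next lemma produces a third function from two. Let $g_1,g_2\in A$ be algebraically independent. Define a derivation $\delta$ of $A$ by $(\delta g)s=dg_1\wedge dg_2\wedge dg$. Let $C$ be the smooth completion of a general fibre of $(g_1,g_2)$, possibly disconnected. Writing $s=dg_1\wedge dg_2\wedge\omega_C$ defines a holomorphic $1$-form $\omega_C$ on $C$. Put
\[\alpha=\sum_{\omega_C(P)=0}(1+\ord_P\omega_C).\]
Each component of $C$ has genus at least $2$, so it contributes at least $3$ to $\alpha$.

\begin{lem}\label{jac}
\begin{enumerate}
\item $\ord_E\delta g\ge\ord_E(gg_1g_2)-a(E)$ for every $E$.
\item There is $g_0\in A$ such that $\delta^Ng_0$ has degree at least $\alpha N$ on $C$, and at least $3N$ on each component.
\item If $B\ni g_1,g_2$ has dimension $2$ and its weights bound the degrees of its generators, then $K_Y^3\ge3\mu(B)/(\deg g_1+\deg g_2+2)$.
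\end{enumerate}
\end{lem}
\begin{proof}
A wedge of logarithmic differentials has at most a simple pole, which gives (1). The zeros of $\omega_C$ lie over $D$, so some $g_0\in A$ has a pole at each of them. At such a point $\delta=d/\omega_C$ raises the pole order by exactly $1+\ord_P\omega_C$. This gives (2). By (1), $\delta$ raises $\deg$ by at most $\deg g_1+\deg g_2+2$. Apply \eqref{bez} to $B[\delta^Ng_0]$ and let $N\to\infty$ to get (3).
\end{proof}

\section{Birational geometry of $3$-folds with $p_g=1$ and $h^{2,0}=0$}\label{s4}

In this section $Y$ is as in Setting~\ref{set}, with $q=h^{2,0}=0$ and $v=K_Y^3<\frac1{12}$. Let $\pi:Y'\to Y$ be a minimal model, and write $K=K_{Y'}$ and $D'=\pi^*D$.

\subsection{Baskets}

\begin{prop}\label{basket}
We have $P_2=1$ and $P_3=2$. The basket is
\[\{(1,2),(1,3),(1,5)\},\quad\{(2,5),(1,4)\}\quad\text{or}\quad\{(2,7),(1,2)\},\]
and $v$ is $\frac1{30}$, $\frac1{20}$ or $\frac1{14}$ respectively.
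\end{prop}
\begin{proof}
If $1,x,y\in A$ are linearly independent and have degree at most $3$, then $x,y$ are algebraically independent. Otherwise Lemma~\ref{res}(1) with $a=\frac23$ would give $v\ge\frac8{75}$.

\medskip
{\bf Step 1.} We show that $P_2=1$.

Otherwise $P_3\ge3$ and $P_4\ge5$ by \eqref{RR2}. Choose $x\notin\bC$, $y\notin\langle1,x\rangle$ and $z\notin\langle1,x,y,x^2\rangle$ of degrees at most $2,3,4$. If they are algebraically independent, then $v\ge\frac2{24}$ by \eqref{bez}, since $Y$ is not rational. If not, their relation has weight at least $5$, and Lemma~\ref{jac}(3) gives $v\ge\frac37\cdot\frac5{24}$. Both contradict $v<\frac1{12}$.

\medskip
{\bf Step 2.} We show that $P_3=2$.

Otherwise \eqref{RR2} forces $P_3=3$, $\sum b=2$ and $\sum b^2/r=v$. Then \eqref{RR} gives $d_m=m$ for $m\le4$, so $P_5=10$. If $|5K|$ is generically finite, then $125v\ge14$ by Lemma~\ref{res}(2). If not, its image is a surface of degree at least $8$, and Lemma~\ref{jac}(3) gives $v\ge\frac38\cdot\frac8{25}$. Both are impossible.

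Now $\sum b=3$ and $0<\sum b^2/r-1<\frac1{12}$. The solutions are the three stated baskets and $\{2\times(1,2),(1,r)\}$ with $r\ge13$.

\medskip
{\bf Step 3.} We exclude the last family.

Here $v=1/r$ and $(P_3,P_4,P_5,P_6)=(2,4,6,9)$. Let $S\subset Y'$ be a general member of the movable part of $|3K|$, and put $n=2r(K^2\cdot S)\le6$.

Suppose that $n<6$. Since $P_2=1$, the fixed part on $Y$ does not contain $D$. So $r$ is odd and $D=D_1+D_2$, where the $D_i$ are prime, possibly equal, with $K_Y^2\cdot D_i=\frac1{2r}$. The fixed part is $(6-n)D_2$, and $n\ge3$.

Put $T=2S-nK$, and write $T\sim jK$ near the point of index $r$. Then $2T-2jK$ is Cartier and $K^2\cdot T=0$. Hence $r\mid j$ and $2T$ is Cartier. For the strict transform $D_i'$ we have $0\le K\cdot S\cdot D_i'\le\frac n{2r}$. So the half-integer $K\cdot T\cdot D_i'$ vanishes, that is, $K\cdot S\cdot D_i'=\frac n{4r}$. Thus $n$ is even. It follows that $n=4$, $D_1\ne D_2$, and $K\cdot S\cdot E=0$ for every other component $E$ of $D'$.

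In either case let $L$ be the pullback of $K$ to a resolution of $S$, so $L^2=\frac n{2r}$. We claim that $S$ carries an $N$-dimensional space of functions whose polar divisor $M$ satisfies $L\cdot M\le\kappa L^2$, where
\[(n,\kappa,N)=(6,6,7),\quad(4,5,4)\quad\text{or}\quad(4,3,3).\]
For $n=6$, restrict $R_6$, with kernel $R_3$. For $n=4$, the kernel of restriction on $R_5$ is $V=H^0(Y,2D_1+4D_2)$. If $\dim V\le2$, use $R_5$. Otherwise use $V$, which restricts injectively because no nonzero element of $R_3$ vanishes to order $4$ along $D_1$.

If $M$ is big, then $2(N-2)\le M^2\le\kappa^2L^2$ by Lemma~\ref{res}(2) and the Hodge index theorem. This gives $r\le12$. Otherwise $(N-1)L\cdot C\le\kappa L^2$ for a moving curve $C$, and $L\cdot C\ge\frac14$ by Lemma~\ref{res}(1). This leaves only $r=13$ and $(n,\kappa,N)=(4,5,4)$. But then $26L\cdot C$ is an integer, so $\frac{21}{26}\le\frac{10}{13}$, a contradiction.
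\end{proof}

\subsection{The volumes $\frac1{20}$ and $\frac1{14}$}\

In these cases $Y'$ has two non-Gorenstein points, both cyclic quotients. The divisor $D$ is prime, since $1/v$ is the Cartier index of $K$. Put $c=\lct(Y,D)$.

\begin{lem}\label{centre}
If $c<1$, there is a point $P\in Y'$ of index $r\in\{4,5,7\}$ such that $\lct_P(Y',D')=c$ and some $w\in R_r$ does not vanish at $P$.
\end{lem}
\begin{proof}
By tie-breaking, choose an lc pair $(Y,\Delta)$ with $\Delta\sim_\bQ c'K_Y$ and $c'<1$, whose unique lc place $E$ computes $c$. Its centre $Z\subsetneq D$ is a point or a smooth curve.

Let $\mathcal Q_m$ be the quotient of $\OO_Y(mK_Y)$ by the sections whose divisor contains $Z$. For $m\ge2$, Nadel vanishing shows that $\mathcal Q_m$ has no higher cohomology and that $R_m\to H^0(\mathcal Q_m)$ is onto. In particular $H^0(\mathcal Q_2)=0$.

The same Euler characteristic $\chi(\mathcal Q_m)$ can be computed on $Y'$. By orbifold Riemann--Roch, it is a polynomial in $m$ plus one function of period $r_P$ for each non-Gorenstein point $P$, of index $r_P$, on the centre $Z'\subset Y'$ of $E$.

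Suppose that $Z$ is a point of index $r$. Then $\chi(\mathcal Q_m)$ is $1$ if $r\mid m$ and $0$ otherwise. So $r\ge3$, and $r\mid r_P$ for some $P\in Z'$. As also $r_P\mid r$, we are done.

Suppose that $Z$ is a curve of genus $g$. Then $\mathcal Q_m=\OO_Z(\lfloor mG\rfloor)$ for a $\bQ$-divisor $G$ of degree $K_Y\cdot Z$, whose denominators $r_i$ are the local indices of $Y$. Apply subadjunction \cite{Kaw} on the cyclic cover defined by a general very ample pluricanonical divisor. With the Hurwitz formula this gives
\[2g-2+\sum(1-1/r_i)<2\deg G.\]
So $\deg\lfloor2G\rfloor>2g-2$. Since $H^0(\mathcal Q_2)=0$, we get $g=0$ and $\deg\lfloor2G\rfloor=-1$. Hence $G$ has two fractional points, with denominators $4,5$ or $2,7$.

Let $P$ be the point of index $r=5$ or $7$. The periodic part of $\chi(\mathcal Q_m)$ shows that $P\in Z'$. Finally $\deg\lfloor rG\rfloor\ge0$, so $\mathcal Q_r$ is globally generated.
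\end{proof}

\begin{prop}\label{2014}
If $v=\frac1{20}$, then $Y$ has type $(\frac1{20},\frac74)$. If $v=\frac1{14}$, then $Y$ has type $(\frac1{14},\frac{19}{16})$.
\end{prop}
\begin{proof}
By Lemma~\ref{lct} we need $c\ge\frac13$, respectively $c\ge\frac1{15}$. Assume $c<1$, take $P,r,w$ from Lemma~\ref{centre}, and choose $x\in R_3\setminus\bC s^3$.

The ring $R$ is Gorenstein with $a$-invariant $1$, because $q=h^{2,0}=0$. The curve $\{s=x=0\}$ has degree $3v$, which is less than the reciprocal of the index of the other non-Gorenstein point. So all its components contain $\pi(P)$, and $s,x,w$ is a regular sequence.

Put $m=5,4,10$ for $r=4,5,7$. Then $mK_Y$ is Cartier along the finite set $\Sigma=\{s=x=w=0\}$. This is clear for $r=7$. For $r=4,5$, the degree $3rv$ of $\Sigma$ is less than $1$, so $\Sigma$ is the other non-Gorenstein point.

The ring $T=R/(s,x,w)$ has $H^1_{\mathfrak m}(T)_m\simeq T_{5+r-m}^\vee$. This vanishes, since $P_2=1$, and since $(P_3,\dots,P_6)=(2,3,4,5)$ when $v=\frac1{20}$. So some $g\in R_m$ vanishes nowhere on $\Sigma$.

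The general curve $\{x=t_1s^3,\ g=t_2s^m\}$ therefore has no component in $D$. Its degree $3mv$ is $\frac34$, $\frac35$ or $\frac{15}7$, with denominator $r$. So its strict transform passes through $P$. On the smooth index one cover at $P$, the multiplicity of $D'$ is thus at most $3$, $3$ or $15$. The bounds on $c$ follow.
\end{proof}

\subsection{The volume $\frac1{30}$}\

Use the coordinates of Theorem~\ref{known}(3), and regard $x,y,z$ as elements of $A$ by setting $s=1$.

\begin{prop}\label{30}
If $v=\frac1{30}$, then $Y$ has type $(\frac1{30},\frac{3113}{1290})$. It has type $(\frac1{30},\lambda)$ for some larger $\lambda$, unless
\begin{equation}\label{ext}
G_{28}\equiv y^7+xz^5+ay^2z^4 \pmod s
\end{equation}
after rescaling. In that case $x^9s$ occurs in $G_{28}$, and
\begin{equation}\label{rho}
\rho(x)\le\tfrac{70}{43},\qquad\rho(y)\le\tfrac{90}{43},\qquad\rho(z)\le\tfrac{112}{43}.
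\end{equation}
\end{prop}
\begin{proof}
Apply Reid's necessary condition for canonical hyperquotients \cite[Theorem~4.6]{Reid} at the coordinate points $P_y,P_z,P_x$, with the weightings $\frac14(1,3,1,2)$, $\frac15(2,1,3,3)$ and $\frac13(1,1,2,2)$. It shows that $G_{28}$ contains $y^7$, $xz^5$, and one of $x^9s$, $x^8y$.

A repeated factor of $G_{28}|_{s=0}$ could vanish at neither $P_y$ nor $P_z$, so its degree would be divisible by $20$. Hence there is none, and $(Y,D)$ is lc outside a finite set. Since $R_2=\bC s^2$, Nadel vanishing shows that it is lc wherever $2K_Y$ is Cartier. It is lc at $P_z$ because of the term $xz^5$. Only $P_x$ remains, and we may assume that $x^8y$ does not occur.

Then $y,z,w$ are coordinates on the index one cover at $P_x$, and $D$ is given by $w^2=g$, where
\[g=a_1z^2+a_2y^2z+a_3y^4+a_4yz^3+a_5y^3z^2+a_6y^5z+y^7+z^5+ay^2z^4.\]
So $c=\lct(Y,D)=\min\{1,\frac12+\lct(g)\}$. We bound $\lct(g)$ by the threshold of a weighted initial form, according to the first nonzero $a_i$.
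\begin{itemize}
\item For $i=1,2$ the threshold is at least $\frac12$.
\item For $i=3$ it is at least $\frac9{20}$, and for $i=5$ at least $\frac25$.
\item For $i=4$, the initial form for the weights $(1,2)$ is $y$ times a cubic in $z,y^2$. Its threshold is $\frac37$ unless the cubic is a cube $z'^3$. In that case an initial form in $y,z'$ is $yz'^3+y^{10}$ or $yz'^3+y^8z'$ up to scaling. The thresholds are $\frac25$ and $\frac9{23}$.
\end{itemize}
In all these cases $c\ge\frac{41}{46}$, and Lemma~\ref{lct} gives $\lambda=\frac{70}{29}>\frac{3113}{1290}$.

Now let $a_1=\dots=a_5=0$. For divisors centred away from $P_x$, the inequalities in \eqref{rho} follow from log canonicity. In the chart at $P_x$ they read
\[59\ord s\le70\ell,\quad 82\ord s\le90\ell+43\ord y,\quad103\ord s\le112\ell+43\ord z.\]
They hold along $D$. As $w^2-g$ is Newton nondegenerate, it remains to test monomial valuations. For these, $\ell=\ord(yzw)$ and $\ord s\le\min\{7\ord y,5\ord z,2\ord w\}$, and all three follow.

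The triple $x,y,z$ now gives $\epsilon=\frac2{60}$ and
\[\lambda=4-\tfrac{70}{129}-\tfrac{90}{172}-\tfrac{112}{215}=\tfrac{3113}{1290}.\]
If $a_6\ne0$, then $c=\frac{43}{50}>\frac{59}{70}$, and the bound on $\rho(x)$ improves.
\end{proof}

\section{Birational geometry of $3$-folds with $p_g=1$ and $h^{2,0}>0$}\label{s5}

\begin{thm}\label{twoform}
Let $Y$ be as in Setting~\ref{set}, with $q=0$ and $h^{2,0}>0$. Then $Y$ has one of the types
\[(\tfrac1{24},\tfrac{25}{12}),\ (\tfrac1{25},\tfrac{61}{30}),\ (\tfrac2{45},\tfrac{11}6),\ (\tfrac3{80},\tfrac{67}{30}),\ (\tfrac7{160},\tfrac{19}{10}),\ (\tfrac3{56},\tfrac{23}{14}).\]
\end{thm}

\subsection{A projective structure on the leaves}\

Fix a holomorphic $2$-form $\eta\ne0$. Define a derivation $\partial$ of $A$ by $(\partial g)s=dg\wedge\eta$. It satisfies $\ord_E\partial g\ge\ord_Eg-a(E)$.

Following \cite{BDY1}, call $E$ \emph{transverse} if $\eta|_E\ne0$, and \emph{tangent} otherwise. Since $\eta$ is closed, this describes the position of $E$ relative to the foliation defined by $\partial$. Exceptional divisors over $Y$ are uniruled \cite{HM}, so transverse divisors lie on $Y$. Since $\int\eta\wedge\bar\eta\wedge c_1(K_Y)>0$, the divisor $D$ has a transverse component.

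Consider a component of $D$ of multiplicity $e$. If it is tangent, $\partial$ lowers orders along it by at most $e$. If it is transverse, then near a general point there are analytic coordinates $\zeta,t_1,t_2$ with
\[\eta=dt_1\wedge dt_2,\qquad s=d\tau\wedge\eta,\qquad\tau=\zeta^{e+1},\qquad\partial=\partial/\partial\tau.\]

Let $\sigma$ be the coefficient of $s$ with respect to a local generator of $K$ on an index one cover. The derivation $V=\sigma\partial$ is regular. Put $\phi=\partial\sigma/\sigma$.

\begin{lem}\label{h}
There is $h\in A$ such that $\kappa=\sigma^2(h-\frac12\partial\phi-\frac14\phi^2)$ is regular for every local generator. We have $\rho(h)\le2$, and $\ord h\ge-2e$ along tangent components of $D$. Along transverse components,
\begin{equation}\label{pole}
h=c_e\tau^{-2}(1+O(\zeta^2)),\qquad c_e=-\frac{e(e+2)}{4(e+1)^2}.
\end{equation}
\end{lem}
\begin{proof}
Multiplying $\sigma$ by a unit $u$ changes $\frac12\partial\phi+\frac14\phi^2$ by $(2Vb+b^2)/4\sigma^2$, where $b=Vu/u$. These differences form a cocycle in $\OO_Y(2D)$. As $H^1(Y,2K_Y)=0$, the function $h$ exists. The estimates follow from $h=\frac12\partial\phi+\frac14\phi^2+\kappa/\sigma^2$.
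\end{proof}

Give $\partial^ih$ weight $i+2$, and abbreviate $\partial h,\dots,\partial^4h$ by $p,x,y,z$. Put
\[\cP_n=\bC[h,\dots,\partial^{n-2}h]\subseteq A,\qquad\cP=\bigcup\cP_n,\qquad\bK=\bC(h,p).\]
An element of $\cP$ of weight at most $w$ has $\rho\le w$.

The functions $h,p$ are algebraically independent (cf.\ \cite[Lemma~3.2]{Yu}). Indeed, $h$ is nonconstant by \eqref{pole}. If $p$ were algebraic over $\bC(h)$, then $q=0$ would give $s=\psi(t)dt\wedge\eta$ for a rational function $t$. The integral of $\eta\wedge\bar\eta$ over the fibres of $t$ is a positive constant. So $\psi\,dt$ would be square integrable on $\bP^1$, which is impossible.

Thus $\cP$ has transcendence degree $\nu\in\{2,3\}$. Put
\[\theta=\begin{cases}[\bC(Y):\Frac\cP]\,\lim_n\mu(\cP_n)&\text{if }\nu=3,\\ \lim_n\mu(\cP_n)&\text{if }\nu=2.\end{cases}\]
As in \eqref{bez}, if $B\subseteq\cP$ has dimension $\nu$, then
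\begin{equation}\label{theta}
\theta\ge d\,\mu(B),
\end{equation}
where $d$ is the index of $\Frac B$ in $\bC(Y)$ if $\nu=3$, and in $\Frac\cP$ if $\nu=2$.

Let $\delta,C,\alpha$ be as in Lemma~\ref{jac} for $(g_1,g_2)=(h,p)$. The derivation $\delta$ raises $\rho$ by at most $6$. It lowers orders by at most $6e+1\le7e$ along tangent components of $D$. By \eqref{pole}, it lowers them by at most $6e+4\le10e$ along transverse ones. So $\delta$ raises $\deg$ by at most $10$.

\subsection{Sections from semi-invariants}\

Introduce a variable $T$ with $\partial T=h-T^2$. Define
\[Q_0=1,\qquad(n+2)Q_{n+1}=\partial Q_n+2(n+1)TQ_n.\]
The variable $T_0=\sigma(T-\phi/2)$ satisfies $VT_0=\kappa-T_0^2$, and $\sigma^{n+1}Q_n$ satisfies the same recursion with $V,T_0$ in place of $\partial,T$. By induction,
\begin{equation}\label{cov}
\sigma^{n+1}Q_n=\sum_i\binom ni b_iT_0^{n-i},\quad b_0=\sigma,\quad(i+2)b_{i+1}=Vb_i+i\kappa b_{i-1}.
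\end{equation}
Likewise $Q_n=T^n+\sum_{i\ge2}\binom nia_iT^{n-i}$. Here $a_i$ is a differential polynomial in $h$, homogeneous of weight $i$, in which $\partial^{i-2}h$ occurs.

Let $g$ be a symmetric polynomial in the roots of $Q_n$ which depends only on their differences. Suppose that it is homogeneous of degree $w$ and has degree at most $d$ in each root. Then $g\in\cP_n$ has weight $w$. By \eqref{cov}, $\sigma^{w+d}g$ is a polynomial in the regular functions $b_i$. Hence $\deg g\le w+d$.

For $n\ge2j$, consider all products of $j$ differences of roots with $2j$ distinct indices. Let $I_j$ be the algebra generated by the power sums of these products. Its elements of weight $w$ satisfy
\begin{equation}\label{Ij}
\deg g\le(1+1/j)w,\qquad\rho(g)\le w.
\end{equation}

In the space of jets $(h,\dots,\partial^{n-2}h)$, the power sums vanish exactly on the set $N_j$ where $Q_n$ has a root of multiplicity greater than $n-j$. For a polynomial $\sigma(\zeta)$ with $\sigma(0)=1$, put
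\[\tau=\int_0^\zeta\sigma\,d\zeta,\qquad\phi=\frac{d\log\sigma}{d\tau},\qquad h_\sigma=\frac12\frac{d\phi}{d\tau}+\frac14\phi^2.\]
The identity \eqref{cov} with $\kappa=0$ shows that $N_j$ consists of the jets of the $h_\sigma$ with $\deg\sigma<j$. In particular $\dim N_j\le j-1$.

A \emph{relation} is a nonzero differential polynomial vanishing on $h$. Its \emph{top part} is its part of highest weight. Let $Z_n$ be the cone in the space of jets defined by the top parts of all relations of $\cP_n$. It has dimension $\nu$ for large $n$. Call $j$ \emph{admissible} if $\dim(Z_n\cap N_j)<\nu$ for all large $n$. The value $j=\nu$ is always admissible.

\begin{lem}\label{types}
Let $j$ be admissible. If $\nu=3$, then $Y$ has type
\[\Big(\frac{j\theta}{3(j+1)},\ \frac{11}6+\frac1{j+1}\Big).\]
If $\nu=2$ and $\delta$ raises $\deg$ by at most $k\ge6$, then $Y$ has type
\[\Big(\frac{3j\theta}{2k(j+1)},\ \frac52+\frac1{j+1}-\frac6k\Big).\]
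When $\Frac\cP=\bK$, the factor $3$ in the last formula may be replaced by $\alpha$.
\end{lem}
\begin{proof}
Let $\nu=3$. Cut $Z_n$ successively by general homogeneous elements of $I_j$, $I_2$ and $I_1$. The dimension drops at each step, so we obtain a system of parameters. If its weights are $w_i$, then $\cP_n$ has rank $\mu(\cP_n)\prod w_i$ over the algebra it generates. Apply \eqref{Ij} and let $n\to\infty$.

For $\nu=2$, use $I_j$ and $I_1$, and take as third function $\delta^Ng_0$ from Lemma~\ref{jac}, with $N\to\infty$.
\end{proof}

Let $\Psi$ be a differential polynomial which is homogeneous in weight. A \emph{balance} of $\Psi$ is a number $c\ne0$ with $\Psi(c\tau^{-2})=0$. Let $\mathcal S_j(\Psi)$ be the set of $\sigma$ as above with $\deg\sigma<j$ and $\Psi(h_\sigma)=0$.

\begin{lem}\label{bal}
Suppose that $\dim\mathcal S_j(\Psi)\ge\nu$. Then $\Psi$ has at least $\nu$ balances. If moreover $\Psi$ has order at most $\nu$, it is not homogeneous in the ordinary degree.
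\end{lem}
\begin{proof}
The set $\mathcal S_j(\Psi)$ is stable under affine changes of $\zeta$, after renormalizing $\sigma(0)=1$. It contains some $\sigma$ with two distinct roots. Expanding $h_\sigma$ at a root of multiplicity $e$ and at infinity gives the distinct balances $c_e$ and $c_{\deg\sigma}$.

If $\nu=3$, there is a curve of such root configurations modulo affine changes. The moduli space of configurations of distinct points is affine. So in some limit a few, but not all, of the roots collide. This gives balances $c_e,c_{e'},c_{\deg\sigma}$ with $e<e'<\deg\sigma$.

Finally, suppose that $\Psi$ is homogeneous in degree. The functions $th_\sigma$ with $t\in\bC^*$ then form a translation invariant family of solutions. By their behaviour at infinity, this family has dimension greater than $\nu$. So $\Psi$ has order greater than $\nu$.
\end{proof}

Call a relation \emph{ordinary} if $\dim\mathcal S_j(\Psi)<\nu$ for all $j$ and all irreducible factors $\Psi$ of its top part. If an ordinary relation exists, then \emph{every $j$ is admissible}. Indeed, $Z_n$ satisfies more and more derivatives of the top part as $n$ grows, and finitely many of them define $\mathcal S_j$.

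\subsection{The case $\nu=3$}\

If $\theta\ge\frac16$, then $j=3$ gives the type $(\frac1{24},\frac{25}{12})$. So assume $\theta<\frac16$. By \eqref{theta},
\begin{equation}\label{degC}
\text{an element of $\cP$ of weight $w$ has degree less than $w$ on $C$.}
\end{equation}
Thus $C$ is connected and $d=[\bC(Y):\bK(x)]\in\{2,3\}$. Let $\Phi(h,p,x,y)$ be the irreducible relation, and $W$ its weight. If $\theta\ge\frac2{15}$ and an ordinary relation exists, then $j\to\infty$ gives the type $(\frac2{45},\frac{11}6)$.

\begin{lem}\label{ord}
A relation is ordinary in each of the following cases.
\begin{enumerate}
\item Its top part has weight $6$ and contains $z$.
\item Its top part has order at most $3$ and weight at most $9$, and its quadratic part is not a nonzero multiple of $3py-4x^2$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1) there are at most two balances. In (2), the monomials of an irreducible factor $\Psi$ have at most three consecutive degrees. So if $\Psi$ has three balances, each of its parts of fixed degree vanishes on $\tau^{-2}$, and none is a single monomial. Two or more monomials share a weight and a degree only in the sets
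\[\{hx,p^2\},\quad\{hy,px\},\quad\{py,x^2\},\quad\{h^2x,hp^2\},\quad\{h^2y,hpx,p^3\}.\]
Hence $\Psi$ is homogeneous in degree, or it has weight $8$ and contains $3py-4x^2$. Apply Lemma~\ref{bal}.
\end{proof}

{\bf Case 1.} $y\in\bK(x)$.

By \eqref{theta}, $\theta\ge2W/120$, so $W\le9$. Suppose that the top part of $\Phi$ contains $3py-4x^2$. Then $y=4x^2/(3p+l(h))+\cdots$ with $l$ linear, and $z=20x^3/(3p+l(h))^2+\cdots$. This contradicts \eqref{degC}. So $\Phi$ is ordinary, and it suffices to prove $\theta\ge\frac2{15}$.

This is clear if $W\ge8$. Otherwise $\Phi=l(h)y-P(h,p,x)$, where $\deg l\le1$ and $P$ has weight at most $7$.

Suppose that $l=h+l_0$. If $z$ has a double pole along $l=0$, then the relation between $h,p,x,z$ has weight at least $10$, so $\theta\ge\frac{20}{144}>\frac2{15}$. The coefficient of that pole is $(P_x-p)P$, so we may assume that $P$ contains $px$ with coefficient $1$. Grade $h,p,x$ by $0,1,2$. The leading part of $\partial$ is $p\partial_h+x\partial_p+(px/l)\partial_x$, and it kills $x/l$. Hence $\partial^8h=x^4/l^3+\cdots$ has degree at least $8$ on $C$, and $\theta\ge\frac8{2\cdot3\cdot10}=\frac2{15}$.

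Suppose that $l=1$. Along a transverse component $D_1$ of $D$, the linearized equation $\xi'''=P_x\xi''+P_p\xi'+P_h\xi$ has the three independent Puiseux solutions $h_\tau,h_{t_1},h_{t_2}$. By Fuchs' criterion,
\[P_x=O(\tau^{-1}),\qquad P_p=O(\tau^{-2}),\qquad P_h=O(\tau^{-3}).\]
With \eqref{pole} this forces $P=(12/c_e)hp+(\text{terms of weight at most }4)$. The indicial equation $m(m-1)(m-2)=12m-24$ has roots $-3,2,4$. So $h$ is a Laurent series in $\tau$, whose coefficients are polynomials in those of $\tau^2$ and $\tau^4$.

Consequently $\ord_{D_1}$ has ramification index at least $e+1\ge2$ over $\bK(x)$. Its residue degree is also at least $2$, because $D_1$ carries a holomorphic $2$-form and so is not rational. Thus $d\ge4$, a contradiction.

\medskip
{\bf Case 2.} $y\notin\bK(x)$.

If $d=2$, the covering involution negates both $s$ and $\eta$, so it commutes with $\partial$ and fixes $y$. Hence $d=3$, and $(x,y)$ maps $C$ birationally to a plane curve. This curve has degree at most $4$ by \eqref{degC}.

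Contracting $\eta$ with the normal directions of $C$ shows that $x\omega_C$ is holomorphic. As $x$ has degree $3$, the genus is not $2$. So $C$ is a smooth plane quartic, $W\ge16$, and $\theta\ge W/120\ge\frac2{15}$. A general combination of $x,y,z$ has degree at most $5$, and $h^0(K_C+P)=3$ for every point $P$. Therefore
\begin{equation}\label{lin}
z\in\bK+\bK x+\bK y.
\end{equation}

Suppose that $W\ge18$. Parametrize $N_4$ by $h,p$ and $t=b_1(0)$. When $h=p=0$ we have $b_i(0)=t^i$ for $i\le3$, and so $a_i=-\binom{i-1}3(-t)^i$. Thus $x,y,z$ have degrees exactly $4,5,6$ in $t$. So the top part of \eqref{lin}, cleared of denominators, does not vanish on $N_4$. Hence $j=4$ is admissible, and $\theta\ge\frac3{20}$ gives the type $(\frac1{25},\frac{61}{30})$.

Suppose that $W\le17$. It suffices to show that \eqref{lin} is ordinary. Write
\[\Phi=ax^4+bx^3y+\phi_0y^3+\phi_1xy^2+\phi_2x^2y+\phi_3x^3+\cdots,\]
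with $a,b\in\bC$ and $\phi_i\in\bC[h,p]$ of weight at most $i+2$. In particular $0\ne\phi_0\in\bC[h]$. Differentiating $\Phi=0$ and using \eqref{lin} gives an identity in $\bK[x,y]$:
\begin{equation}\label{darb}
p\Phi_h+x\Phi_p+y\Phi_x+z\Phi_y=\chi\Phi,\qquad\chi\in\bK.
\end{equation}

If $b=0$, then $a\ne0$. The coefficients of $x^3y$ and $x^4$ give $\partial_p\phi_2=-4a$ and $a\chi=\partial_p\phi_3$. So $z\Phi_y$ is a polynomial of weight at most $19$. The polynomial $\Phi_y$ has weight at least $11$, and its coefficients $3\phi_0,\phi_2$ are coprime. Hence \eqref{lin} expresses $z$ as a polynomial of weight at most $8$, linear in $x,y$, and Lemma~\ref{ord} applies.

If $b\ne0$, the coefficient of $x^2y^2$ gives $\partial_p\phi_1=-3b$. Suppose that the expression for $z$ has a pole along a prime of $\bC[h,p]$, or has weight greater than $6$. Taking the corresponding leading terms in \eqref{darb} gives $\bar z\,\bar\Phi_y=\bar\chi\,\bar\Phi$. So $\bar\Phi=\psi(x)\bar z^{\,i}$, and its quartic part forces $i=1$. Thus $\bar\Phi$ is linear in $y$. In the first case this contradicts the coprimality of $\phi_0$ and $\phi_1$. In the second it contradicts the presence of $pxy^2$, which has weight $17$. So Lemma~\ref{ord}(1) applies.

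\subsection{The case $\nu=2$}\

If $\theta\ge\frac38$, then $j=2$ and $k=10$ give the type $(\frac3{80},\frac{67}{30})$. So assume $\theta<\frac38$. By \eqref{theta}, the irreducible relation $\Phi(h,p,x)$ has weight $W\le8$, and $y$ has degree at most $3$ on the curve $\Phi=0$ over $\bC(h)$.

\medskip
{\bf Step 1.} We show that $\Phi$ is ordinary.

Suppose that $\Phi$ contains both $x^2$ and $hp^2$. Then the curve has two points at infinity, where $x\sim\beta(h)p$ with $\beta'\ne0$. There $y\sim\beta'p^2$, so $y$ has degree at least $4$, a contradiction. Hence every irreducible factor of the top part has weight at most $6$. Such a factor has at most one balance or is homogeneous in degree, so Lemma~\ref{bal} applies.

If $\theta\ge\frac7{24}$, we now get the type $(\frac7{160},\frac{19}{10})$. So assume $\theta<\frac7{24}$. Then $W\le6$, $y$ has degree at most $2$ in $p$, and
\[l(h)x=ap^2+(b_1h+b_0)p+P(h),\qquad\deg l\le1,\quad\deg P\le3.\]

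\medskip
{\bf Step 2.} We improve the bound for $\delta$.

Regard $x$ as a function of $h,p$. The Lie derivative of $dh\wedge dp$ along $\partial$ is $x_p\,dh\wedge dp$.

Suppose that $l=h+l_0$. Then $\theta\ge\frac14$. Since $y=(2a^2-a)p^3/l^2+\cdots$, we have $a\in\{0,\frac12\}$. Along a transverse component $x_p=(-4a+o(1))/\tau$, so $dh\wedge dp=O(\tau^{-2})$ in the coordinates $\tau,t_1,t_2$. Thus $\delta$ lowers orders there by at most $3(e+1)$. Taking $k=7$ gives the type $(\frac3{56},\frac{23}{14})$.

Suppose that $l=1$. As $dh\wedge dp$ is meromorphic, $x_p=O(\tau^{-1})$. With \eqref{pole} this gives
\begin{equation}\label{second}
x=b_0p+P(h),\qquad\deg P=2.
\end{equation}
Again we can take $k=7$, and $\theta\ge\frac16$. If $\alpha\ge5$, we obtain the same type, because $\frac5{84}>\frac3{56}$.

\medskip
{\bf Step 3.} We exclude \eqref{second} with $\alpha\le4$.

Here $C$ is connected of genus $2$. Choose a second holomorphic form $u\omega_C$ over $\bK$ and put $t=\delta u$. Then $\bC(Y)=\bK(u,t)$ and $t^2=\sum f_iu^i$, a separable polynomial of degree $5$ or $6$. Translate $u$ so that its subleading coefficient is zero.

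The poles of $u$ on $C$ are divisors where $s$ vanishes and $h$ is finite. They are tangent by \eqref{pole}. Hence $\partial u=\beta u+\beta'$ with $\beta,\beta'\in\bK$. From $[\partial,\delta]=b_0\delta$ we get $\partial t=(\beta+b_0)t$. Differentiating the equation of $C$ then gives $\beta'=0$.

It follows that $t/u$ and all nonzero $f_iu^{i-2}$ are eigenfunctions of $\partial$ with constant eigenvalues. The exponents $i-2$ which occur have greatest common divisor $1$ or $2$. So there is an eigenfunction $G=u^2/\varphi$ with $\varphi\in\bK$, and $\bC(Y)=\bK(t/u,\sqrt{G\varphi})$.

Along a transverse component of $D$, eigenfunctions are power series in $\tau$ of order zero. Also $h$ is a Laurent series in $\tau$, since the indicial roots of \eqref{second} are $-3$ and $4$. But some rational function has fractional order in $\tau$, as $e\ge1$. So $\varphi$ has odd order.

Choose an irreducible $Q\in\bC[h,p]$ which occurs in $\varphi$ with odd exponent and has nonzero order in $\tau$. If $Q$ divided $\partial Q$, the quotient would have weight at most $1$, and $Q$ would be an eigenfunction. So $\partial$ is transverse to $\{Q=0\}$ in the coordinates $h,p,G$.

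Let $E$ be a divisor of $\bC(Y)$ above $\{Q=0\}$. It is ramified, so $\partial$ is transverse to $E$ and has a pole along it. Hence $E$ is a transverse component of $D$ on which $h$ is finite. This contradicts \eqref{pole}, and Theorem~\ref{twoform} is proved.\qed

\section{Proofs of Theorem \ref{main} and Theorem \ref{moduli}}\label{s6}

\subsection{The inequality}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $p_g=p_g(X)$. We may assume that $p_g\ge2$ and that the movable part of $|K_X|$ is free. Let $S$ be a general irreducible element of it.

If $|K_X|$ is not composed with a pencil, then $p_g\ge3$ and $p_g(S)\ge p_g-1$. Lemma~\ref{res}(1) and Theorem~\ref{known}(1) give
\[\Vol(X)\ge\frac18\Vol(S)\ge\frac{2p_g-7}{12}\ge\frac{p_g-4}{12}.\]
If $|K_X|$ is composed with a pencil and $\Vol(S)\ge\frac1{12}$, then Lemma~\ref{res}(1) with $a=p_g-1$ gives the same bound $(p_g-4)/12$. This has slope $\frac1{12}$ and takes the value $6.75$ at $p_g=85$.

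Otherwise $p_g(S)=1$ and $q(S)=0$ by Theorem~\ref{known}(2). By Propositions~\ref{basket}, \ref{2014} and \ref{30} and Theorem~\ref{twoform}, a very general fibre has one of the types below. Proposition~\ref{slope} bounds $\Vol(X)$ by a linear function of $p_g$. We list its slope and its value at $p_g=85$, with decimals truncated.
\[\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|c|}\hline
(\epsilon,\lambda)&\epsilon\lambda&\epsilon(86\lambda-8)\\\hline
(1/30,\ 3113/1290)&0.08043&6.6511\\
(1/20,\ 7/4)&0.08750&7.1250\\
(1/14,\ 19/16)&0.08482&6.7232\\
(1/24,\ 25/12)&0.08680&7.1319\\
(1/25,\ 61/30)&0.08133&6.6746\\
(2/45,\ 11/6)&0.08148&6.6518\\
(3/80,\ 67/30)&0.08375&6.9025\\
(7/160,\ 19/10)&0.08312&6.7987\\
(3/56,\ 23/14)&0.08801&7.1403\\\hline
\end{array}\]
The first row is exactly \eqref{noether}, and every other bound is strictly larger for $p_g\ge85$. The inequality for arbitrary $p_g$ follows from $8\epsilon\le\frac47<\frac12+\frac{3113}{38700}$.
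\end{proof}

\subsection{The equality case}

\begin{proof}[Proof of Theorem~\ref{moduli}(1)]
Let $X$ be a hypersurface \eqref{model} with canonical singularities, and $F$ a fibre. Since $43+59+82+103=287$, adjunction gives $K_{X/\bP^1}=\OO(1)$. So $K_X=\OO(1)-2F$ is ample, $p_g(X)=43n-1$, and
\[K_X^4=\frac1{30}\Big(n\big(43+\tfrac{59}3+\tfrac{82}4+\tfrac{103}5\big)-8\Big)=\frac{3113n-240}{900}.\]
This is equality in \eqref{noether}.

Conversely, assume equality. By the preceding proof, $X$ is fibred over $\bP^1$, and a very general fibre $F$ satisfies \eqref{ext}. So does the generic fibre, up to nonzero coefficients, because $x,y,z$ are unique up to scalars modulo $s$. Keep the notation of Proposition~\ref{slope}, with $u=p_g(X)+1$.

Give $s,x,y,z,w$ the \emph{heights} $0,70,90,112,315$. The terms of greatest height in the equation of $F$ are $w^2,x^9s,y^7,xz^5$. So height defines a filtration of the canonical ring $R$ of $F$ whose graded ring is a domain. For $r\in R_k$ of height $m$, put $\mathfrak w(r)=(k-m/43)u$. Let $\mathfrak h(r)$ be the largest integer $j$ such that $r$ extends to a section of $kK_{X/\bP^1}-jF$. On products, $\mathfrak w$ is additive and $\mathfrak h$ is superadditive.

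\medskip
{\bf Step 1.} We show that $\mathfrak h\ge\mathfrak w$.

This is clear for $m=0$. Otherwise write $r=gs^k$ and $\beta=m/43$. Then $1<\beta<k$, and $\rho(g)\le\beta$ by \eqref{rho}. Apply \eqref{HN} to $r^{43}$. It gives an effective $G\sim_\bQ kK_{X/\bP^1}-\mathfrak w(r)F$ with $G|_F=\operatorname{div}(r)$. For rational $\beta<\beta'<k$ put
\[\Delta=(1-1/\beta')G+(k/\beta'-1)\cD\sim_\bQ(k-1)K_{X/\bP^1}-\vartheta F.\]
Here $\vartheta\to\mathfrak w(r)$ as $\beta'\to\beta$. Since $\ord_Eg+\beta'a(E)>0$ for all $E$, the section $r$ lies in the multiplier ideal of $\Delta|_F$. By the Ohsawa--Takegoshi theorem \cite{Man}, it extends to $kK_{X/\bP^1}-(j+1)F$ for every integer $j<\vartheta$. Thus $\mathfrak h(r)\ge\mathfrak w(r)$.

\medskip
{\bf Step 2.} We show that $\mathfrak h=\mathfrak w$.

The sum of $\mathfrak h$ over any basis of $R_k$ is at most $\deg\cE_k$. The sum of $\mathfrak w$ over a basis adapted to height gives asymptotically the bound \eqref{noether}. Suppose that $\mathfrak h(r)=\mathfrak w(r)+\varepsilon$ with $\varepsilon>0$ for some $r\in R_k$. Then $\mathfrak h\ge\mathfrak w+N\varepsilon$ on $r^NR_{Nk}\subset R_{2Nk}$, a subspace whose relative dimension tends to $\frac18$. A basis adapted to both height and this subspace makes \eqref{noether} strict, a contradiction.

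\medskip
{\bf Step 3.} We recover the equation.

Since $\mathfrak w(x)=59u/43$ is an integer, $u=43n$. By Step 2, the height filtration of $\cE_k$ is its Harder--Narasimhan filtration. The piece of height $m$ is a sum of copies of $\OO(n(43k-m))$. So the associated graded algebra is a twist of a constant algebra. Its generic fibre identifies this constant algebra with
\[\bC[s,x,y,z,w]/(w^2-x^9s-y^7-xz^5).\]
Harder--Narasimhan filtrations on $\bP^1$ split. Hence the five generators lift to line subbundles of degrees $43n,59n,82n,103n,287n$, which generate $\bigoplus\cE_k$. After completing the square, their relation has the form \eqref{model}. This relative canonical model has ample canonical divisor, so it is the canonical model of $X$.
\end{proof}

\subsection{Irreducibility and dimensions of the moduli spaces}

\begin{proof}[Proof of Theorem~\ref{moduli}(2)]
Take $c_{000}$ with simple roots and all other $c_{ijk}$ zero. The hypersurface is quasismooth. Its singular locus consists of three curves, of transversal types $\frac12(1,1,1)$, $\frac13(1,2,2)$ and $\frac15(1,4,4)$, so it is terminal. The equations \eqref{model} with canonical singularities therefore form a nonempty open subset of an affine space. By (1), this set maps onto the moduli space, which is thus irreducible and unirational.

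The sum in \eqref{model} has $103$ terms, and their numbers $630-70i-90j-112k$ add up to $19878$. So the affine space has dimension $19878n+103$.

An isomorphism between two members preserves the canonical fibration and the algebra $\bigoplus\cE_k$. Up to a finite group, it is therefore induced by $\mathrm{GL}_2$ and the substitutions
\[x\mapsto x+e_{70}s^3,\quad y\mapsto y+e_{20}xs+e_{90}s^4,\quad z\mapsto z+e_{22}ys+e_{42}xs^2+e_{112}s^5,\]
where $e_i$ is a binary form of degree $in$. This group has dimension $356n+10$ and acts with finite stabilizers. The moduli space thus has dimension $19522n+93$.
\end{proof}

\end{document}
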